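\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conjU}{Universality conjecture}
\newtheorem*{conjW}{Well-quasi-order conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PL}{\mathsf{PL}_+(I)}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\hor}{\mathfrak h}
\newcommand{\emb}{\hookrightarrow}
\DeclareMathOperator{\supp}{\mathsf{Supp}}

\title[Laminar actions and subgroups of Thompson's group]{Laminar actions and embeddings between subgroups of Thompson's group}
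\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thompson's group $F$, piecewise linear homeomorphisms, laminar actions, elementary amenable groups, well-quasi-orders}

\begin{document}

\begin{abstract}
We disprove two conjectures of Bleak, Brin, and Moore on finitely generated groups of piecewise linear homeomorphisms of the interval. The first predicts that such a group either contains Thompson's group $F$, or embeds in a member of their transfinite chain of elementary amenable groups. We give a three-generated subgroup of $F$ that does neither. The second predicts that the finitely generated subgroups of $F$ are well-quasi-ordered by embeddability. We show that this order contains the lattice of finite subsets of $\N$, and hence infinite antichains. The examples come from blowing up an orbit in a laminar action, and embeddings between them are controlled by a horograding. In contrast, both conjectures hold for finitely presented groups: a finitely presented group of piecewise linear orientation-preserving homeomorphisms of the interval is abelian or contains $F$.

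\smallskip
{\noindent\footnotesize\textbf{MSC2020:} Primary 20F65, 20E07. Secondary 20E22, 37C85, 37E05, 06A07.}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\PL$ be the group of orientation-preserving homeomorphisms of $I=[0,1]$ that are piecewise linear with finitely many breakpoints. Thompson's group $F$ is the subgroup of maps with dyadic breakpoints and slopes in $2^{\Z}$. This paper concerns the problem of deciding when one finitely generated subgroup of $\PL$ embeds in another. A theorem of Brin \cite{Bri99} shows that a very weak dynamical condition forces a subgroup of $\PL$ to contain a copy of $F$. The remaining subgroups, called \emph{$F$-less}, are thus expected to admit a precise description.

The solvable subgroups were analysed by Navas \cite{Nav04} and Bleak \cite{Ble08}. The first finitely generated example beyond them is the Brin--Navas group $B$ \cite{Bri05,Nav04}, which is elementary amenable. It contains every finitely generated solvable subgroup of $\PL$, by work of Bleak (see \cite[\S1.2]{BBM21}). Bleak, Brough, and Hermiller \cite{BBH21} showed that it embeds in every finitely generated non-solvable one.

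Bleak, Brin, and Moore \cite{BBM21} extended the progression $\Z$, $\Z\wr\Z$, $B$ to a sequence $(G_\xi)_{\xi<\varepsilon_0}$ of finitely generated elementary amenable subgroups of $F$. It starts with $G_n\cong\Z^n$ for finite $n$, and $G_\xi$ embeds in $G_\eta$ exactly when $\xi\le\eta$. Write $\mathfrak F$ for the set of finitely generated subgroups of $F$ up to mutual embeddability, ordered by the embeddability relation $\emb$. They proposed the following \cite[Conjectures 2 and 3]{BBM21}.

\begin{conjU}
Every finitely generated $F$-less subgroup of $\PL$ embeds in $G_\xi$ for some $\xi<\varepsilon_0$.
\end{conjU}

\begin{conjW}
The order $(\mathfrak F,\emb)$ has no infinite antichain and no infinite strictly decreasing sequence.
\end{conjW}

The first statement strengthens the conjecture of Brin and Sapir that $F$-less subgroups of $\PL$ are elementary amenable. It holds for solvable groups by Bleak's result, since $B$ is one of the groups $G_\xi$. Regarding the second, the closest earlier result that we know is the construction of two incomparable elements of $\mathfrak F$ in \cite[Theorem 4]{BBM21}. For the related problem of which subgroups of $\PL$ embed in $F$, see Hyde and Moore \cite{HM23}.

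\subsection{Results}
We show that both conjectures are false.

\begin{introthm}[Failure of universality]\label{t-universal}
There is a three-generated elementary amenable subgroup $W$ of $F$ which does not embed in $G_\xi$ for any $\xi<\varepsilon_0$.
\end{introthm}

\begin{rem}
The group $W$ is a permutational wreath product $\Z\wr_\Omega B$, and it is an extension of a locally solvable group by $\Z$. It is therefore close to the smallest conceivable counterexample: by the results recalled above, any counterexample contains $B$.
\end{rem}

\begin{introthm}[Infinite antichains]\label{t-antichain}
The set of finite subsets of $\N$, ordered by inclusion, embeds in $(\mathfrak F,\emb)$. The groups in the image can be chosen elementary amenable and without fixed points in $(0,1)$. In particular $(\mathfrak F,\emb)$ is not a well-quasi-order.
\end{introthm}

\begin{rem}
It follows that $\mathfrak F$ contains every countable partial order in which each element has finitely many predecessors. If fixed points are allowed, an elementary algebraic argument even gives an infinite antichain of metabelian groups (Proposition \ref{p-metabelian}). We do not decide whether $\mathfrak F$ has an infinite strictly decreasing sequence. Our examples are elementary amenable, so they do not contradict the conjecture of Brin and Sapir.
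\end{rem}

The third result shows that no counterexample of either kind is finitely presented.

\begin{introthm}[Finitely presented groups]\label{t-fp}
Every finitely presented subgroup of $\PL$ is abelian or contains a copy of $F$.
\end{introthm}

Thus the finitely presented $F$-less subgroups of $\PL$ are the groups $\Z^n$, and the finitely presented subgroups of $F$ form a chain of type $\omega+1$ in $\mathfrak F$.

\subsection{The classification theorem for a family of laminar actions}
Our method comes from the work of Brum, Matte Bon, Rivas, and Triestino on actions of solvable groups on the line \cite{BMRTb}, which builds on their memoir \cite{BMRTa}. They use the supports of commuting conjugates to produce an invariant family of non-crossing intervals, and they grade this family by a simpler action, through what they call a \emph{horograding}. An element that shifts the grading behaves like a homothety, and its centre is a canonical base point. This is how they classify the actions of $\Z\wr\Z$ \cite[Proposition 6.1]{BMRTb}.

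The group $B$ has an action of this type, horograded by a cyclic action. We blow up the centre of a homothety to an interval $J$, and let a metabelian group act inside $J$. For each non-empty finite set $A\subset\Z$ this gives a finitely generated elementary amenable group $H_A\le F$, defined in \S\ref{s-HA}.

\begin{introthm}\label{t-main}
Let $A,A'\subset\Z$ be non-empty and finite. Then $H_A$ embeds in $H_{A'}$ if and only if some affine bijection of $\Q$ sends $A$ into $A'$.
\end{introthm}

The main point is that an abstract embedding must respect the horogradings up to a scalar. It then matches the centres of the homotheties, and with them the data placed inside $J$. Theorem \ref{t-antichain} is a direct consequence.

Theorem \ref{t-universal} uses the same blow-up. We show that in every piecewise linear copy of $W$, some element expands an orbital while fixing a subinterval of it pointwise. The two halves of such an element, together with the element having that orbital, generate a group containing $F$. On the other hand, the groups $G_\xi$ are closed under taking halves. For Theorem \ref{t-fp}, we show that every finitely generated non-abelian $F$-less group has an orbit of breakpoints that is graded by a cyclic action, and that a finite presentation forbids this.

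Section \ref{s-prelim} contains the preliminaries, and Section \ref{s-laminar} studies the blown-up actions. Theorems \ref{t-main} and \ref{t-antichain} are proved in Section \ref{s-embeddings}, Theorem \ref{t-universal} in Section \ref{s-universal}, and Theorem \ref{t-fp} in Section \ref{s-fp}.

\section{Notation and preliminaries}\label{s-prelim}

\subsection{Piecewise linear homeomorphisms}
Groups act on the left, and $[f,g]=fgf^{-1}g^{-1}$. The \emph{support} $\supp(f)$ is the set of points moved by $f$, and its connected components are the \emph{orbitals} of $f$. Supports and orbitals of groups are defined in the same way. A \emph{bump} is a map with exactly one orbital. If $O$ is an orbital of $f$, we write $f_O$ for the bump with support $O$ that agrees with $f$ on $O$. The \emph{extended support} of $f$ is the interior of the closure of $\supp(f)$, taken in $(0,1)$.

The group $F$ is not elementary amenable \cite{CFP96}, so elementary amenable groups are $F$-less. We will use two criteria for containing $F$.

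\begin{thm}[Brin \cite{Bri99}]\label{t-brin}
Let $O$ be an orbital of $G\le\PL$. Suppose that the restriction to $O$ of some $g\in G$ is trivial near one end of $O$ but not near the other. Then $G$ contains a copy of $F$.
\end{thm}

\begin{thm}[Bleak {\cite[\S3.3]{Ble08}}, see also \cite{HM23}]\label{t-bleak}
Let $G\le\PL$ be $F$-less and let $x\in[0,1)$. Then the right slopes at $x$ of the elements of $G$ fixing $x$ form a discrete, hence cyclic, group.
\end{thm}

The next two lemmas are standard; compare \cite{BrS85,BrS01,Ble08}.

\begin{lem}\label{l-commute}
Let $f,g\in\PL$ and let $O$ be an orbital of $f$. If $g$ commutes with $f$, then it commutes with $f_O$. If $g$ commutes with $f_O$, then $gO=O$ and the following hold.
\begin{enumerate}
\item\label{i-slope} Among the maps commuting with $f_O$, the restriction $g|_O$ is determined by its slope at the left end of $O$.
\item\label{i-free} Either $g$ is trivial on $O$, or $O$ is an orbital of $g$.
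\item\label{i-cyclic} There are integers $p\ge1$ and $q$ such that $g^p=f^q$ on $O$.
\end{enumerate}
\end{lem}

\begin{proof}
A map commuting with $f$ permutes its finitely many orbitals and preserves their order, so it preserves each of them. This gives the first two assertions.

The set of fixed points of $g$ in $O$ is $f$-invariant. If $g$ has slope $1$ at the left end of $O$, this set contains an initial segment of $O$, and so it equals $O$. This proves \eqref{i-slope}. If the set is non-empty, then it accumulates at the left end, which forces slope $1$. This proves \eqref{i-free}. Finally, \eqref{i-cyclic} follows from the theorem of Brin and Squier \cite{BrS01} that two commuting bumps in $\PL$ with the same support generate a cyclic group.
\end{proof}

\begin{lem}\label{l-dichotomy}
Let $f,g\in\PL$, and suppose that $f$ commutes with $gfg^{-1}$. For every orbital $O$ of $f$, either $g$ commutes with $f_O$, or $\overline O$ is contained in an orbital of $g$.
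\end{lem}

\begin{proof}
The interval $gO$ is an orbital of $gfg^{-1}$. If it meets $O$, then $gO=O$ by Lemma \ref{l-commute}\eqref{i-free}. In this case $f$ and $gfg^{-1}$ have the same slope at the left end of $O$, so they agree on $O$, and $g$ commutes with $f_O$. If $gO$ is disjoint from $O$, then $g$ has no fixed point in $\overline O$.
\end{proof}

We also recall how wreath products arise. Let $P$ be a group supported in an interval $V$, and let $v$ be a homeomorphism such that the intervals $v^jV$, $j\in\Z$, are pairwise disjoint. Then $\langle P,v\rangle\cong P\wr\Z$, and each of its elements can be written uniquely as
\begin{equation}\label{e-wreath}
g=\Big(\prod_{j\in\Z}v^jp_jv^{-j}\Big)v^e,\qquad e\in\Z,\quad p_j\in P,
\end{equation}
with finitely many $p_j$ non-trivial. We have $gV=v^eV$. If $e=0$, then $g$ agrees with $p_0$ on $V$.

\subsection{Laminations and horogradings}
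We adapt the terminology of \cite{BMRTa,BMRTb} to the interval $(0,1)$. A \emph{prelamination} is a family $\Lcal$ of non-empty open intervals with closure in $(0,1)$, any two of which are nested or disjoint. Its elements are called \emph{leaves}. An action of a group $G$ is \emph{laminar} if it preserves a prelamination that covers $(0,1)$.

Only horogradings by cyclic actions will be needed. Given an epimorphism $\chi\colon G\to\Z$, a \emph{horograding by $\chi$} is a map $\hor\colon\Lcal\to\Z$ that is non-decreasing with respect to inclusion and satisfies
\[\hor(gl)=\hor(l)+\chi(g)\qquad(g\in G,\ l\in\Lcal).\]
We call $\hor(l)$ the \emph{height} of $l$.

\section{Blowing up the Brin--Navas group}\label{s-laminar}

\subsection{The construction}
Fix an interval $J=[c,d]\subset(0,1)$ with dyadic endpoints $c<d$.

\begin{dfn}\label{d-triple}
An \emph{admissible triple} $(\tau,u,R)$ consists of two elements and a subgroup of $\PL$ with the following properties.
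\begin{enumerate}
\item The map $\tau$ preserves $J$, moves every point of $(0,c)$ to the left, and moves every point of $(d,1)$ to the right.
\item The map $u$ is a bump whose support $l_0$ contains $J$ and has closure in $(0,1)$. The intervals $u^j(\tau^{-1}l_0)$, $j\in\Z$, are pairwise disjoint.
\item The group $R$ is supported in $J$ and normalised by $\tau$.
\end{enumerate}
We write $H(\tau,u,R)$ for the group $\langle\tau,u,R\rangle$.
\end{dfn}

Throughout this section we fix an admissible triple and put $H=H(\tau,u,R)$. For $k\in\Z$, let $u_k=\tau^ku\tau^{-k}$ and $l_k=\tau^kl_0=\supp(u_k)$. Then
\[\overline{l_{k-1}}\subset l_k,\qquad\bigcup_kl_k=(0,1),\qquad\bigcap_kl_k=J.\]
For $n\ge m-1$, set $N_{m,n}=\langle R,u_m,\dots,u_n\rangle$, so that $N_{m,m-1}=R$. This group is supported in $l_n$. The intervals $u_n^jl_{n-1}$ are pairwise disjoint, so
\begin{equation}\label{e-tower}
N_{m,n}=N_{m,n-1}\wr\langle u_n\rangle\qquad(n\ge m).
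\end{equation}
The union $N$ of the groups $N_{m,n}$ is normalised by $\tau$, and its elements are trivial near $0$ and $1$. Hence $H=N\rtimes\langle\tau\rangle$. Let $\chi\colon H\to\Z$ be the homomorphism with kernel $N$ such that $\chi(\tau)=1$.

\begin{lem}\label{l-algebra}
The following hold.
\begin{enumerate}
\item\label{i-EA} If $R$ is solvable, then $N$ is locally solvable and $H$ is elementary amenable.
\item\label{i-nonsolv} For every $n$, the group $\langle u_k:k\le n\rangle$ is not solvable.
\item\label{i-iso} Up to isomorphism, $H$ depends only on the abstract group $R$ and the automorphism of $R$ induced by $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Passing from a solvable group $P$ to $P\wr\Z$ raises the derived length by exactly one. So \eqref{i-EA} follows from \eqref{e-tower}, and \eqref{i-nonsolv} follows from \eqref{e-tower} for the triple $(\tau,u,\{1\})$.

For \eqref{i-iso}, let $(\tau',u',R')$ be admissible, and let $\theta\colon R\to R'$ be an isomorphism intertwining the conjugations by $\tau$ and $\tau'$. By \eqref{e-tower}, it extends to isomorphisms $N_{m,n}\to N'_{m,n}$ sending $u_k$ to $u'_k$. These agree on common generators, so they define an isomorphism $N\to N'$. It intertwines the conjugations by $\tau$ and $\tau'$, since it does so on generators. It therefore extends to the semi-direct products.
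\end{proof}

\subsection{Two examples}\label{s-examples}
Fix $t\in F$ that satisfies the first condition of Definition \ref{d-triple} and is trivial on $J$. Choose a bump $u\in F$ whose support contains $J$ and has closure in $(0,1)$. After replacing $u$ by a large power, the second condition holds too. We keep these maps $t$ and $u$ for all our examples.

The group $B=H(t,u,\{1\})$ is the Brin--Navas group. Next, let $s\in F$ be a bump supported in $J$, and define
\[W=H(t,u,\langle s\rangle)=\langle t,u,s\rangle\le F.\]
By Lemma \ref{l-algebra}, the group $W$ is elementary amenable. Lemma \ref{l-blocks}\eqref{i-block} below, applied to $B$, shows that $W$ is the wreath product $\Z\wr_\Omega B$ over the set $\Omega$ of translates of $J$.

\subsection{The horograding}
We return to a general admissible triple. Let $\Lcal$ be the $H$-orbit of $l_0$, that is, the set of intervals $gl_k$ with $g\in N$ and $k\in\Z$. The translates of $J$ under $H$, or equivalently under $N$, are called \emph{blocks}.

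\begin{lem}\label{l-blocks}
Let $g\in N$.
\begin{enumerate}
\item\label{i-leaf} For every $k$, the intervals $gl_k$ and $l_k$ are equal or disjoint.
\item\label{i-block} Either $gJ$ is disjoint from $J$, or $g$ agrees on $J$ with an element of $R$. In particular, distinct blocks are disjoint.
\item\label{i-kernel} If $g$ preserves every interval of $\Lcal$, then it is supported in the union of the blocks.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $m\le k\le n$ with $g\in N_{m,n}$. We claim that for $m-1\le i\le n$, either $gl_i\cap l_i=\varnothing$, or $g$ agrees on $l_i$ with an element of $N_{m,i}$. This is clear for $i=n$, and it passes from $i$ to $i-1$ by \eqref{e-tower} and \eqref{e-wreath}. The cases $i=k$ and $i=m-1$ give \eqref{i-leaf} and \eqref{i-block}.

For \eqref{i-kernel}, we prove the following by induction on $n\ge m-1$. If $g\in N_{m,n}$ preserves $\gamma l_i$ for all $\gamma\in N_{m,n}$ and all $m-1\le i\le n$, then $g$ is a product of conjugates of elements of $R$. The case $n=m-1$ is trivial. For $n\ge m$, write $g$ as in \eqref{e-wreath}, with $P=N_{m,n-1}$ and $v=u_n$. Since $g$ preserves $l_{n-1}$, we have $e=0$. Then $g$ acts on $u_n^jl_{n-1}$ as $u_n^jp_ju_n^{-j}$, so every $p_j$ satisfies the hypothesis for $n-1$.
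\end{proof}

\begin{prop}\label{p-horograding}
The family $\Lcal$ is an $H$-invariant prelamination covering $(0,1)$. The formula $\hor(gl_k)=k$, for $g\in N$, defines a horograding by $\chi$. If $\hor(l)<\hor(l')$, then either $\overline l\subset l'$ or $l\cap l'=\varnothing$.
\end{prop}

\begin{proof}
Let $l=gl_k$ and $l'=g'l_{k'}$, with $g,g'\in N$ and $k\le k'$. Then $l\subseteq gl_{k'}$, and $\overline l\subset gl_{k'}$ if $k<k'$. By Lemma \ref{l-blocks}\eqref{i-leaf}, the interval $gl_{k'}$ is equal to $l'$ or disjoint from it. So $l$ and $l'$ are nested or disjoint, and they are distinct when $k<k'$. Thus $\hor$ is well defined and monotone, and the last assertion holds. Equivariance follows because $\tau$ normalises $N$ and $\tau l_k=l_{k+1}$.
\end{proof}

\subsection{Centres of homotheties}
Let $h\in H$ satisfy $\chi(h)\ne0$. Near $0$ and $1$ it agrees with $\tau^{\chi(h)}$, so it moves points near the two ends in opposite directions. Its set of fixed points in $(0,1)$ is therefore compact and non-empty. We call the convex hull of this set the \emph{centre} of $h$, and denote it by $E(h)$. The first part of the next result is a version of \cite[Proposition 8.2.10]{BMRTa} for our non-minimal actions.

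\begin{prop}\label{p-centre}
Let $h\in H$ satisfy $\chi(h)\ne0$.
\begin{enumerate}
\item\label{i-noend} The centre $E(h)$ contains no endpoint of a leaf.
\item\label{i-J} If $hJ=J$, then $E(h)=J$, and every element of $N$ commuting with $h$ belongs to $R$.
\item\label{i-exists} If some non-trivial element of $N$ commutes with $h$, then $h$ preserves a block.
\end{enumerate}
In particular, if $R$ is solvable, then so is the centraliser of $h$ in $H$.
\end{prop}

\begin{proof}
Choose $n$ with $E(h)\subset l_n$. If a leaf $l$ has an endpoint in $E(h)$, then so does $h^jl$ for every $j\in\Z$. For a suitable $j$ this leaf has height greater than $n$, so it contains $l_n$ or is disjoint from it. In neither case does it have an endpoint in $l_n$. This proves \eqref{i-noend}.

Both endpoints of a block are limits, from outside the block, of endpoints of leaves. So \eqref{i-noend} implies that $E(h)$ is contained in every block that it meets. Moreover, suppose that a non-trivial $g\in N$ commutes with $h$. Then the infimum and the supremum of $\supp(g)$ are points of $(0,1)$ fixed by $h$, and hence $\supp(g)\subset E(h)$.

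If $hJ=J$, then $J\subset E(h)$, and so $E(h)=J$. An element $g$ as above is then supported in $J$, and it lies in $R$ by Lemma \ref{l-blocks}\eqref{i-block}. This proves \eqref{i-J}.

In general, such an element $g$ preserves all leaves, by \eqref{i-noend}. By Lemma \ref{l-blocks}\eqref{i-kernel} its support meets a block $J'$, and so $E(h)\subset J'$. The blocks $J'$ and $hJ'$ both contain $E(h)$, so they coincide. This proves \eqref{i-exists}.

By \eqref{i-J} and \eqref{i-exists}, the centraliser of $h$ meets $N$ in a subgroup of a conjugate of $R$. The last assertion follows.
\end{proof}

We can now show that embeddings respect the horogradings.

\begin{prop}\label{p-rigid}
Let $H'=H(\tau',u',R')=N'\rtimes\langle\tau'\rangle$ come from an admissible triple with $R'$ solvable, and let $\chi'\colon H'\to\Z$ be the associated homomorphism. For every embedding $\varphi\colon H\to H'$ there is an integer $k\ne0$ such that $\chi'\circ\varphi=k\chi$.
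\end{prop}

\begin{proof}
Every $g\in N$ is supported in some $l_n$. It therefore commutes with $u_{n+1}\langle u_i:i\le n\rangle u_{n+1}^{-1}$, which is not solvable. So the centraliser of $\varphi(g)$ is not solvable, and Proposition \ref{p-centre} gives $\chi'(\varphi(g))=0$. Hence $\chi'\circ\varphi=k\chi$ for some $k\in\Z$. If $k=0$, then the finitely generated non-solvable group $\langle\tau,u\rangle$ embeds in the locally solvable group $N'$, which is impossible.
\end{proof}

\section{Classification of embeddings}\label{s-embeddings}

\subsection{The groups $H_A$}\label{s-HA}
Let $A\subset\Z$ be non-empty and finite. For each $a\in A$ choose a bump $x_a\in F$ supported in $J$, so that these bumps have pairwise disjoint supports. Choose also a bump $y_a\in F$ supported in a fundamental domain of $x_a$. With $t$ and $u$ as in \S\ref{s-examples}, put
\[\sigma=\prod_{a\in A}x_a,\qquad\tau=t\prod_{a\in A}x_a^{a},\qquad R_A=\langle\sigma,\ y_a\ (a\in A)\rangle.\]
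Here $x_a^a$ is the $a$-th power of $x_a$. Identifying $x_a^jy_ax_a^{-j}$ with $X^jy_a$, we have
\[R_A=M_A\rtimes\langle\sigma\rangle,\qquad M_A=\bigoplus_{a\in A}\Z[X,X^{-1}]\,y_a.\]
The maps $\tau$ and $\sigma$ commute, and
\begin{equation}\label{e-weights}
\text{conjugation by $\tau^m\sigma^n$ multiplies the summand of index $a$ by $X^{am+n}$.}
\end{equation}
So $(\tau,u,R_A)$ is admissible, and we define $H_A=H(\tau,u,R_A)$. This subgroup of $F$ is generated by $|A|+3$ elements and has no fixed point in $(0,1)$. It is elementary amenable by Lemma \ref{l-algebra}.

\begin{proof}[Proof of Theorem \ref{t-main}]
We mark the objects associated with $A'$ by a prime.

Suppose first that an affine bijection $f$ of $\Q$ sends $A$ into $A'$. Write $f(a)=(na-j)/k$, where $k\ge1$, $n\ne0$, and $j$ are integers. Put
\[\tau_1=(\tau')^k(\sigma')^j,\qquad R_1=\langle(\sigma')^n,\ y'_{f(a)}\ (a\in A)\rangle.\]
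The assignment $\sigma\mapsto(\sigma')^n$, $P(X)y_a\mapsto P(X^n)y'_{f(a)}$ is an isomorphism from $R_A$ to $R_1$. By \eqref{e-weights}, the element $\tau_1$ multiplies the summand of index $f(a)$ by $X^{kf(a)+j}=(X^n)^a$. So $\tau_1$ normalises $R_1$, and this isomorphism intertwines the conjugations by $\tau$ and $\tau_1$. Since $k\ge1$, the triple $(\tau_1,u,R_1)$ is admissible. Lemma \ref{l-algebra}\eqref{i-iso} now gives $H_A\cong H(\tau_1,u,R_1)\le H_{A'}$.

Conversely, let $\varphi\colon H_A\to H_{A'}$ be an embedding. By Proposition \ref{p-rigid}, we have $\chi'\circ\varphi=k\chi$ with $k\ne0$. The element $\varphi(\sigma)\in N'$ is non-trivial and commutes with $\varphi(\tau)$. By Proposition \ref{p-centre}\eqref{i-exists}, after composing $\varphi$ with an inner automorphism we may assume that $\varphi(\tau)$ preserves $J$. Then $\varphi(\sigma)\in R_{A'}$ by Proposition \ref{p-centre}\eqref{i-J}.

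For $a\in A$, the element $y_a$ commutes with $\tau\sigma^{-a}$. The map $\varphi(\tau\sigma^{-a})$ preserves $J$ and has non-zero image under $\chi'$. Proposition \ref{p-centre}\eqref{i-J} therefore gives $\varphi(y_a)\in R_{A'}$ as well.

By Lemma \ref{l-blocks}\eqref{i-block}, the element $\varphi(\tau)(\tau')^{-k}\in N'$ agrees on $J$ with some $r\in R_{A'}$. Let $j$ and $n$ be the images of $r$ and $\varphi(\sigma)$ in $R_{A'}/M_{A'}=\Z$. On the summand of index $b\in A'$, conjugation by $\varphi(\tau)$ is multiplication by $X^{kb+j}$, and conjugation by $\varphi(\sigma)$ is multiplication by $X^n$.

Fix $a\in A$, and let $c_a=[\sigma,y_a]=(X-1)y_a$. Then $\varphi(c_a)$ is a non-trivial commutator in $R_{A'}$, so it lies in $M_{A'}$ and has a non-zero component of some index $b\in A'$. Since $c_a$ does not commute with $\sigma$, we have $n\ne0$. Since $c_a$ commutes with $\tau\sigma^{-a}$, and $\Z[X,X^{-1}]$ is a domain, we have $kb+j-na=0$. Thus the affine bijection $a\mapsto(na-j)/k$ sends $A$ into $A'$.
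\end{proof}

\subsection{Antichains}
For $n\ge2$, the sets $\{0,1,n\}$ are pairwise affinely inequivalent. So the groups $H_{\{0,1,n\}}$ already form an infinite antichain.

\begin{proof}[Proof of Theorem \ref{t-antichain}]
We choose integers $a_0<a_1<\cdots$, starting with $0,1,3$, so that distinct three-element subsets of the sequence are affinely inequivalent. The affine class of a triple $p<q<x$ is given by the ratio $(x-q)/(q-p)$, up to inversion. Distinct pairs $(p,q)$ give distinct non-constant affine functions of $x$. Hence at each step only finitely many values are excluded for the next term, and such a sequence exists.

For a finite set $S\subset\N$, put $A(S)=\{0,1,3\}\cup\{a_{i+3}:i\in S\}$. An affine bijection that sends $A(S)$ into $A(S')$ must preserve $\{0,1,3\}$, so it is the identity. By Theorem \ref{t-main}, the group $H_{A(S)}$ embeds in $H_{A(S')}$ if and only if $S\subseteq S'$.
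\end{proof}

\subsection{The metabelian case}
Omitting the generator $u$ leaves the metabelian group
\[Q_A=\langle\tau,R_A\rangle=M_A\rtimes\Z^2\le F,\qquad\Z^2=\langle\tau,\sigma\rangle,\]
whose support is disconnected. The homomorphism $\chi$ is no longer distinguished, and projective maps take the place of affine ones.

\begin{prop}\label{p-metabelian}
If $|A|\ge2$ and $Q_A$ embeds in $Q_{A'}$, then some element of $\mathsf{PGL}(2,\Q)$ sends $A$ into $A'$. In particular, the groups $Q_{\{0,1,2,n\}}$, $n\ge3$, form an antichain.
\end{prop}

\begin{proof}
Let $\varphi$ be an embedding, and let $\lambda\colon\Z^2\to\Z^2$ be its restriction to $\Z^2$, followed by the quotient by $M_{A'}$. Put $L_a=\{(m,n)\in\Z^2:am+n=0\}$. By \eqref{e-weights}, this is the centraliser of $c_a=[\sigma,y_a]$ in $\Z^2$. Each $\varphi(c_a)$ is a non-trivial element of $M_{A'}$.

If $\lambda(v)=0$, then $\varphi(v)$ commutes with every $\varphi(c_a)$, so $v\in\bigcap_aL_a=\{0\}$. Thus $\lambda$ is invertible over $\Q$. If $\varphi(c_a)$ has a non-zero component of index $b$, then $\lambda(L_a)\subset L_b$. This proves the first assertion.

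The cross-ratio of $(0,1,2,n)$ is $2(n-1)/n\in(1,2)$. Reordering the four points gives no other value in $(1,2)$. So these sets are pairwise projectively inequivalent.
\end{proof}

\section{An obstruction to embedding in the groups $G_\xi$}\label{s-universal}

\subsection{Piecewise linear actions of $W$}
With $u_1=tut^{-1}$, the generators of $W$ satisfy
\begin{equation}\label{e-relations}
[t,s]=[s,usu^{-1}]=[u,u_1uu_1^{-1}]=1,\qquad usu^{-1}\ne u_1su_1^{-1}.
\end{equation}
Indeed, the two entries of each commutator have disjoint supports. The last two elements are non-trivial, and they are supported in the disjoint intervals $l_0$ and $u_1l_0$.

We show that these conditions force a blown-up centre in any piecewise linear action. The argument is modelled on the study of nested supports in \cite[Proposition 6.1]{BMRTb}.

\begin{prop}\label{p-W}
Let $t,u,s$ be any elements of $\PL$ satisfying \eqref{e-relations}. Then there are an orbital $O$ of $u$ and an element $g\in\langle t,s\rangle$ which moves both endpoints of $O$ and is trivial on a non-empty open subinterval of $O$.
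\end{prop}

\begin{proof}
Since $s$ is the product of its bumps, it has an orbital $U$ such that
\begin{equation}\label{e-U}
us_Uu^{-1}\ne u_1s_Uu_1^{-1}.
\end{equation}
By Lemma \ref{l-commute}, the map $t$ commutes with $s_U$. If $u$ did too, then so would $u_1$, contradicting \eqref{e-U}. So Lemma \ref{l-dichotomy} shows that $\overline U$ lies in an orbital $O$ of $u$. As $tU=U$, the orbital of $u_1$ containing $U$ is $tO$.

We claim that $\overline O\subset tO$. Otherwise Lemma \ref{l-dichotomy} implies that $u_1$ commutes with $u_O$. Since $u_1$ is non-trivial on $U\subset O$, Lemma \ref{l-commute}\eqref{i-free} gives $tO=O$. Then $u$ and $u_1$ have the same slope at the left end of $O$, so they agree on $O$. This contradicts \eqref{e-U} and proves the claim. It follows that $t^p$ moves both endpoints of $O$, for every $p\ge1$.

Next we check that $s$ fixes the endpoints of $O$. Suppose that one of them lies in an orbital $V$ of $s$. Then $u$ has a fixed point in $V$, so it commutes with $s_V$ by Lemma \ref{l-dichotomy}. By Lemma \ref{l-commute}\eqref{i-free}, the map $u$ is trivial on $V$. This is impossible, because $V$ meets $O$.

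Finally, Lemma \ref{l-commute}\eqref{i-cyclic} gives $p\ge1$ and $q$ such that $t^p=s^q$ on $U$. The element $g=t^ps^{-q}$ has the required properties.
\end{proof}

Suppose that $g\in\PL$ is trivial on a non-empty open interval $U$. Then $g=g_-g_+$, where $g_-$ is supported to the left of $U$ and $g_+$ to the right. We say that $G\le\PL$ is \emph{closed under splitting} if $g_-$ and $g_+$ belong to $G$ whenever $g$ does, for every such $U$.

\begin{prop}\label{p-split-F}
If $G\le\PL$ is closed under splitting and contains a copy of $W$, then it contains a copy of $F$.
\end{prop}

\begin{proof}
By Proposition \ref{p-W}, there are $u,g\in G$ and an orbital $O=(\alpha,\beta)$ of $u$ such that $g$ moves $\alpha$ and $\beta$ and is trivial on an interval $(x,y)$, with $\alpha<x<y<\beta$. Let $g_-,g_+\in G$ be the corresponding factors. Let $(a,b)$ be the orbital of $g_-$ containing $\alpha$, and let $(a',b')$ be the orbital of $g_+$ containing $\beta$. Both $b$ and $a'$ lie in $O$, so some power $v$ of $u$ satisfies $v(b)>a'$.

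The element $h=vg_-v^{-1}$ is supported in $(0,\beta)$ and has the orbital $(v(a),v(b))$, where $v(a)<\alpha$. The element $g_+$ is supported in $(\alpha,1)$. Hence $(v(a),b')$ is an orbital of $\langle h,g_+\rangle$. On this orbital, $h$ is non-trivial near the left end and trivial near the right end. Theorem \ref{t-brin} applies.
\end{proof}

\subsection{Fast generating sets}
We recall what we need from \cite[\S2]{BBM21}. Let $b$ be a bump with support $(\alpha,\beta)$. A \emph{marking} of $b$ is a choice of points $p<q$ in $(\alpha,\beta)$ such that $b$ or $b^{-1}$ sends $p$ to $q$. The intervals $(\alpha,p)$ and $[q,\beta)$ are the \emph{feet} of $b$. A finite set $S$ of homeomorphisms, each having finitely many marked bumps, is \emph{fast} if no bump occurs in two of its elements and all feet are pairwise disjoint.

Each $G_\xi$ is generated by a \emph{standard generating set}. Such a set is fast, and each of its elements has connected extended support. The remaining conditions in the definition, and the invariant called the \emph{signature}, depend only on the supports, the signs, and the feet of the bumps. Standard generating sets with the same signature generate isomorphic groups \cite[Theorem 2]{BBM21}; see also \cite{BBKMZ}.

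We may therefore replace each bump by the bump with the same support, sign, and feet that is affine on $[\alpha,p]$ and $[p,\beta]$, or whose inverse is, according to which of the two sends $p$ to $q$. We call a fast set of this form \emph{straight}. This gives the following.

\begin{thm}[Bleak--Brin--Moore]\label{t-BBM}
For every $\xi<\varepsilon_0$, the group $G_\xi$ is elementary amenable. It is isomorphic to a subgroup of $\PL$ generated by a straight fast set whose elements have connected extended support.
\end{thm}

The cancellation step in the next proof is the ping-pong argument of \cite{BBKMZ}.

\begin{prop}\label{p-fast}
Let $S\subset\PL$ be a straight fast set whose elements have connected extended support. Then $G=\langle S\rangle$ is closed under splitting.
\end{prop}

\begin{proof}
Let $\mathcal B$ consist of the bumps of the elements of $S$ and their inverses. Define the \emph{source} of $b\in\mathcal B$ to be the left foot if $b$ moves points to the right, and the right foot otherwise. Distinct elements of $\mathcal B$ have disjoint sources. Each $b$ has slope greater than $1$ on its source. On the rest of its support it has slope less than $1$, and it maps this part into the source of $b^{-1}$.

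Let $g\in G$ be trivial on a non-empty open interval $U$. Since $G$ is countable, we can choose $x\in U$ whose orbit contains no endpoint of a foot. Write $g=s_n\cdots s_1$ with $s_i\in S\cup S^{-1}$, and put $x_0=x$ and $x_i=s_i(x_{i-1})$. Call the index $i$ \emph{active} if $s_i$ moves $x_{i-1}$. In this case let $b_i\in\mathcal B$ be the bump of $s_i$ that moves it. If $i$ is not active, then $s_i$ is trivial near $x_{i-1}$, by the choice of $x$.

We claim that the word formed by the bumps $b_i$, for $i$ active, is freely trivial. This word describes a closed path starting at $x$, and the product of the slopes along the path is $g'(x)=1$. Free and cyclic reduction give another closed path with the same product of slopes. Suppose that the cyclically reduced word is non-empty. If a letter $b$ is applied with slope less than $1$, then the next point of the path lies in the source of $b^{-1}$. The next letter, in the cyclic order, is different from $b^{-1}$, so it too is applied with slope less than $1$. Hence the slopes along the path are all less than $1$ or all greater than $1$. This contradiction proves the claim.

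Each element of $\mathcal B$ is a bump of exactly one element of $S\cup S^{-1}$, and inverse bumps belong to inverse elements. So the product of the active letters $s_i$ is trivial as well. Let $h_i$ be the product obtained from $s_i\cdots s_1$ by keeping only the active letters. Then $h_i(x)=x_i$ and $h_n=1$, and therefore
\[g=\prod_{i\text{ not active}}h_i^{-1}s_ih_i,\]
with indices decreasing from left to right. Each factor is trivial near $x$ and has connected extended support, so it is supported on one side of $x$. Factors on opposite sides commute. Collecting the factors on each side shows that $g_-$ and $g_+$ belong to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-universal}]
The group $W\le F$ of \S\ref{s-examples} is three-generated and elementary amenable. By Theorem \ref{t-BBM} and Proposition \ref{p-fast}, each $G_\xi$ is isomorphic to an $F$-less subgroup of $\PL$ that is closed under splitting. By Proposition \ref{p-split-F}, it contains no copy of $W$.
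\end{proof}

\section{The finitely presented case}\label{s-fp}

Let $G\le\PL$ be finitely generated and $F$-less, and suppose that its restriction to an orbital $(a,b)$ is non-abelian. The right slope at $a$ defines a homomorphism on $G$. It is non-trivial, since otherwise the finitely many generators would all be trivial just to the right of $a$. By Theorem \ref{t-bleak}, it gives an epimorphism $\chi\colon G\to\Z$. Let $N$ be the kernel of $\chi$.

Call $w\in(a,b)$ a \emph{tip} if some element of $N$ is trivial on a left neighbourhood of $w$ and has right slope different from $1$ at $w$. The group $N$ contains $[G,G]$, so some $s\in N$ is non-trivial on $(a,b)$. The infimum of $\supp(s)\cap(a,b)$ is then a tip. In the examples of Section \ref{s-laminar}, the left endpoints of the leaves are tips, and the horograding assigns a height to each of them. The next result recovers such a height function in general.

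\begin{prop}\label{p-tips}
There is a tip $w$ whose stabiliser is contained in $N$. Equivalently, $g(w)\mapsto\chi(g)$ is a well-defined map on the orbit of $w$.
\end{prop}

\begin{proof}
Suppose that every tip is fixed by an element outside $N$. In particular some $g_0\notin N$ has a fixed point in $(a,b)$. Let $x$ be the smallest one, and let $Y$ be the closure of the orbit $Gx$ in $(a,b)$. This orbit accumulates at $a$, so $g_0$ fixes some but not all of its points. The transitive action of $G$ on $Gx$ therefore does not factor through the abelian group $G/N$. Thus some $s\in N$ moves a point of $Gx$.

Let $(w,w')$ be the leftmost orbital of $s$ that meets $Y$. It also meets $Gx$. Applying powers of $s$, we see that $Gx$ accumulates at $w$ from the right. Let $w_0\le w$ be the left endpoint of the component of the extended support of $s$ that contains $(w,w')$. Since $s$ is trivial just to the right of $a$, we have $w_0>a$. So $w_0$ is a tip, and $w\in Y$. The set $Y\cap[w_0,w]$ is finite, because it consists of fixed points of $s$, and $s$ has only finitely many fixed points in $[w_0,w]$.

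By assumption, some $g\notin N$ fixes $w_0$. It preserves the ordered set $Y\cap[w_0,b)$, in which $w$ has finitely many predecessors. Hence $g$ fixes $w$. The right slope of $s$ at $w$ is different from $1$. By Theorem \ref{t-bleak}, there are $p\ge1$ and $q$ such that $g^ps^q$ is trivial on a right neighbourhood of $w$. This neighbourhood contains points of $Gx$ in its interior. So some conjugate $h$ of $g^ps^q$ is trivial near $x$, and $\chi(h)=p\chi(g)\ne0$.

Now $(a,x)$ is an orbital of $\langle g_0,h\rangle$. On it, $h$ is trivial near $x$ but not near $a$. By Theorem \ref{t-brin}, the group $G$ contains a copy of $F$, a contradiction.
\end{proof}

We combine this with the following consequence of the splitting theorem of Bieri and Strebel. Applying results of this kind to the slopes at the ends of an orbital goes back to \cite[\S8]{BNS87}.

\begin{thm}[Bieri--Strebel \cite{BiS78}]\label{t-BS}
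Let $G$ be a finitely presented group without non-abelian free subgroups, and let $\chi\colon G\to\Z$ be an epimorphism with kernel $N$. Then there are $\gamma\in G$ with $\chi(\gamma)=\pm1$ and a finitely generated subgroup $K\le N$ such that
\[\gamma^{-1}K\gamma\le K\qquad\text{and}\qquad N=\bigcup_{n\ge0}\gamma^nK\gamma^{-n}.\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{t-fp}]
Suppose that $G\le\PL$ is finitely presented, $F$-less, and non-abelian. Then it is non-abelian on some orbital, and we use the notation above. By Brin and Squier \cite{BrS85}, the group $G$ has no non-abelian free subgroup. Take $\gamma$ and $K$ from Theorem \ref{t-BS}. Take a tip $w$ from Proposition \ref{p-tips}, and an element $s\in N$ showing that $w$ is a tip.

For all large $n$, the element $\gamma^{-n}s\gamma^n$ belongs to $K$, and $\gamma^{-n}(w)$ is one of its breakpoints. By the chain rule, every breakpoint of an element of $K$ lies in the $K$-orbit of a breakpoint of a generator. There are finitely many such orbits. So $\gamma^{-n}(w)=k\gamma^{-m}(w)$ for some $m\ne n$ and some $k\in K$. The element $\gamma^nk\gamma^{-m}$ fixes $w$ and does not belong to $N$. This contradicts the choice of $w$.
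\end{proof}

\end{document}
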